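\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Q}{\mathbb Q}
\newcommand{\pn}[1]{\mathbb P^{#1}}
\newcommand{\D}{\Delta}
\newcommand{\e}{\epsilon}
\newcommand{\tC}{\widetilde C}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}

\begin{document}

\title{Speciality of Curves on Polarized Varieties}
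\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H50, 14C20; Secondary 14F18, 14J32}
\keywords{Speciality theorem, Castelnuovo bound, log canonical centers}

\begin{abstract}
The speciality theorem for space curves is extended to integral curves on any smooth polarized variety. The bound depends only on the canonical degree of the curve and on the degrees of the subvarieties containing it. In $\pn{n}$ it is the inequality asked for by Di Gennaro and Franco, for every $n$ and with no numerical restrictions. The Castelnuovo bound for smooth curves on Calabi--Yau threefolds of Picard number one follows.
\end{abstract}

\maketitle

\section*{Introduction}

The problem of bounding the genus and the speciality of a curve by the degrees of the varieties which contain it goes back to Halphen.
\vskip6pt
{\em The index of speciality $e(C)$ of an integral curve $C\subset\pn{n}$ is the largest integer $e$ such that $H^1(C,\cO_C(e))\neq 0$.}
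\vskip6pt
The speciality theorem of Gruson and Peskine \cite{GP} says that $e(C)\leq d/s+s-4$ for a space curve of degree $d$ lying on no surface of degree less than $s$. Suppose more generally that every $r$-dimensional subvariety of $\pn{n}$ containing $C$ has degree at least $s_r$. Complete intersections then lead one to expect
$$e(C)\leq \frac{d}{s_2}+\frac{s_2}{s_3}+\cdots+\frac{s_{n-2}}{s_{n-1}}+s_{n-1}-(n+1).$$
For $d\gg s_2\gg\cdots\gg s_{n-1}$ this was proved in $\pn{4}$ by Chiantini, Ciliberto and Di Gennaro \cite{CCD}, and in $\pn{5}$ by Di Gennaro and Franco \cite{DF}. The latter raise the question for arbitrary $n$ and obtain partial results. We know of no general answer in the literature.

Less is known when $\pn{n}$ is replaced by a variety $X$ with an ample line bundle $L$, which may have no sections. On a Calabi--Yau threefold of Picard number one the Castelnuovo bound conjecture predicts that curves of degree $d$ have genus at most $d^2/(2L^3)+d/2+1$. Bounds of this type follow from the Bogomolov--Gieseker type conjecture of \cite{BMT}, in the cases where it is available, see \cite{MS, LR}. Without it the inequality is known in large degree up to a linear term \cite{Li}, and under further hypotheses up to a constant term \cite{DRS1, DRS2}.

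We treat both problems by adjunction. As in the work of Angehrn and Siu \cite{AS}, log canonical centers are cut down one after the other, until $C$ is reached. The cutting is done with the basis type divisors of \cite{FO, BJ}. Bases of sections and their mean vanishing orders are also central in the recent proof of Fujita's freeness conjecture \cite{OA}, whose results we do not use.

The essential point is that the bases are chosen only at the end. Two filtrations of a vector space always have a common basis, a fact exploited in K-stability by Abban and Zhuang \cite{AZ}. So the divisors which cut out $C$ can also be made very singular at one general point. In section \ref{chains} this point is moved down the chain of centers to $C$. There it contributes a term to the adjunction formula which cancels the degree of the divisors used.

\vskip6pt
Our results are the following.

{\em Let $C$ be an integral curve on a smooth projective $n$-fold $X$, let $L$ be ample, and let $u_1,\dots,u_{n-1}$ be positive numbers such that
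$$(L\cdot C)^r\leq u_1\cdots u_{r-1}\,(L^r\cdot Z)$$
for every subvariety $Z\supset C$ of dimension $r\geq2$. Then every special line bundle on $C$ has degree at most $K_X\cdot C+u_1+\cdots+u_{n-1}$, [Theorem \ref{main}]. Consequently:
\begin{itemize}
\item the bound on $e(C)$ displayed above holds for every integral curve in $\pn{n}$, [Corollary \ref{proj}];
\item the Castelnuovo bound holds, in every degree, for integral Gorenstein curves on every Calabi--Yau threefold of Picard number one, [Corollary \ref{cy}];
\item for large $k$ the series $|K_X+(n+1+k)L|$ separates any $k+1$ distinct points, [Theorem \ref{points}].
\end{itemize}}
\vskip6pt
We do not classify the curves attaining equality. For curves which are not Gorenstein our inequality controls the speciality and the geometric genus, but we do not obtain the same bound for the arithmetic genus.

\section*{Notation}
We work over $\mathbb C$. Varieties are irreducible and reduced. Throughout, $X$ is a smooth projective variety of dimension $n\geq 2$, $L$ is an ample line bundle on it, $C\subset X$ is an integral curve and $d=L\cdot C$.

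Let $\nu:\tC\to C$ be the normalization and $g$ the genus of $\tC$. The conductor is the effective divisor $\fc$ on $\tC$ for which $\nu_*\cO_{\tC}(-\fc)$ is the largest ideal of $\cO_C$ that is a $\nu_*\cO_{\tC}$-module. Its support is the preimage of the singular locus. We set
$$\sigma(C)=2g-2+\deg\fc .$$
Thus $\sigma(C)\geq 2g-2$, and $\sigma(C)=2p_a(C)-2$ if $C$ is Gorenstein, for instance smooth or a local complete intersection.

\section{Log canonical places}\label{places}

For a prime divisor $E$ on a smooth model $\pi:Y\to X$ let $A(E)=1+\ord_EK_{Y/X}$ be the log discrepancy. The center of $E$ is the subvariety $\pi(E)$. An effective $\Q$-divisor $\D$ is {\em log canonical at $C$} if $\ord_E\D\leq A(E)$ for every $E$ whose center contains $C$. Those $E$ for which equality holds are the {\em places} of $\D$, and their centers are the {\em centers} of $\D$. If $\D$ has a center then it has a smallest one, \cite[1.5]{Ka1}.

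A $\Q$-ideal is a formal product $\fa=\prod\fb_i^{c_i}$ of nonzero ideals with rational exponents $c_i\geq0$. Effective $\Q$-divisors are regarded as $\Q$-ideals. On a log resolution $\pi:Y\to X$ we write $\dv\fa$ for the corresponding $\Q$-divisor. The multiplier ideal is $\cJ(\fa)=\pi_*\cO_Y(K_{Y/X}-\fl{\dv\fa})$. The local vanishing theorem says that the higher direct images of this line bundle are zero, see \cite[9.4]{La}.

The ideal $\cJ(\fa^{1-\e})$ is independent of $\e$ for small $\e>0$, and we denote it by $\cJ_-(\fa)$. A germ $h$ at $p$ lies in $\cJ_-(\fa)_p$ if and only if
\begin{equation}\label{jminus}
\ord_Eh+A(E)\geq\ord_E\fa\quad\text{for every $E$ whose center contains $p$.}
\end{equation}

\begin{definition}
Let $U\subset X$ be an open set meeting the center of $E$. We say that $E$ is {\em isolated on $U$} if there is an effective $\Q$-divisor $G$ on $X$ with $\ord_EG=A(E)$, and with $\ord_{E'}G<A(E')$ for every other prime divisor $E'$ over $X$ whose center meets $U$.
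\end{definition}

The first lemma is the usual tie breaking.

\begin{lemma}\label{tie}
Let $\D$ be log canonical at $C$, with smallest center $Z$. Then $\D$ has a place with center $Z$ which is isolated on an open set meeting $C$.
\end{lemma}
\begin{proof}
Let $\pi:Y\to X$ be a log resolution of $\D$ and $\cI_Z$, obtained by blowing up smooth centers. Let $E_1,\dots,E_s$ be the places of $\D$ which are divisors on $Y$. Some of them have center $Z$, and these are the ones on which $\cI_Z$ has positive order.

Take an effective exceptional divisor whose negative is $\pi$-ample. Add to it a large multiple of $\dv\cI_Z$ and small general multiples of the $E_i$. We get an effective $\Q$-divisor $T$ such that $-T$ is $\pi$-ample and the maximum $\lambda$ of the ratios $\ord_{E_i}T/A(E_i)$ is attained by a single $E=E_i$, with center $Z$. By Bertini's theorem there is an effective $\Q$-divisor $B$ on $X$ with $\pi^*B=T+\Gamma$, where $\Gamma$ is a multiple of a general very ample divisor.

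Put $G=(1-\lambda\e)\D+\e B$ with $\e$ small. Then $\pi^*G-K_{Y/X}$ has simple normal crossings and has coefficient one along $E$. No other component with coefficient at least one has an image containing $C$. Let $U$ be the complement of the images of these other components.
\end{proof}

The next lemma is a form of inversion of adjunction. It says that the restriction of $\cJ_-(\fa)$ to the center of $E$ only sees initial terms along $E$.

\begin{lemma}\label{swap}
Let $E$ be isolated on $U$, let $Z$ be its center and let $p\in Z\cap U$. Let $\fa=\prod\fb_i^{c_i}$ and $\fa'=\prod(\fb'_i)^{c_i}$ be $\Q$-ideals defined near $p$. Assume that $\ord_E\fa=A(E)$ and that, for every $i$,
$$\ord_E\fb'_i=\ord_E\fb_i,\qquad \fb'_i\subset\fb_i+\{h:\ord_Eh>\ord_E\fb_i\}.$$
Then for every $h'\in\cJ_-(\fa')_p$ there is $h\in\cJ_-(\fa)_p$ with $h|_Z=h'|_Z$.
\end{lemma}
\begin{proof}
We work over a small affine neighbourhood of $p$ in $U$. Let $G$ isolate $E$, and let $\pi:Y\to X$ be a log resolution of all the data on which $E$ appears. Fix a rational $0<\e<1$ with $\cJ(\fa^{1-\e})=\cJ_-(\fa)$. Define $F$ by
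$$E+F=(1-\e)\dv\fa+\e\,\pi^*G-K_{Y/X},$$
and define $F'$ in the same way from $\fa'$. Neither contains $E$. By local vanishing $R^1\pi_*\cO_Y(-E-\fl F)=0$. Since the crossings are simple normal, rounding down commutes with restriction to $E$. Hence the map
\begin{equation}\label{onto}
\pi_*\cO_Y(-\fl F)\to\pi_*\cO_E(-\fl{F|_E})
\end{equation}
is surjective. Comparing coefficients, its source is contained in $\cJ(\fa^{1-\e})$.

For $E'\neq E$ the number $\ord_{E'}h'+A(E')$ is at least $\ord_{E'}\fa'$ and is greater than $\ord_{E'}G$. Therefore $h'$ is a section of $\cO_Y(-\fl{F'})$. The hypothesis on the $\fb_i'$ gives $F'|_E\geq F|_E$. So $h'|_E$ lies in the target of (\ref{onto}). Any lift $h$ of it has the required properties.
\end{proof}

We need the canonical bundle formula over a curve.

\begin{theorem}[{\cite[Th. 2]{Ka2}, \cite[Th. 0.1]{Am}}]\label{cbf}
Let $f:E\to\tC$ be a surjective morphism with connected fibers from a smooth projective variety. Let $\Phi$ be a $\Q$-divisor with simple normal crossings whose horizontal coefficients are less than one. Assume that $K_E+\Phi\sim_\Q f^*N$ and that $f_*\cO_E(-\fl\Phi)$ has rank one. For $y\in\tC$ let $1-b_y$ be the largest $\lambda$ such that $(E,\Phi+\lambda f^*y)$ is sub log canonical over $y$. Then
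$$\deg N\geq 2g-2+\sum_y b_y .$$
\end{theorem}

\begin{lemma}\label{adj}
Let $\D$ be log canonical at $C$. Assume it has a place $E$ with center $C$, isolated on an open set meeting $C$. Let $x$ be a smooth point of $C$, and let $z\in\cO_{X,x}$ restrict to a local parameter on $C$. Let $\gamma$ be a real number such that
$$\ord_x(h|_C)\geq c+\gamma-1$$
for every rational $c\geq0$ and every $h\in\cJ_-(\D+c\dv z)_x$. Then
$$\sigma(C)+\gamma\leq(K_X+\D)\cdot C.$$
\end{lemma}
\begin{proof}
Fix $\delta>0$. Choose a rational $c\geq0$ and an integer $j$ with $j<c+\gamma<j+\delta$. Let $G$ isolate $E$, and set $\D_\e=(1-\e)\D+\e G$ for a small rational $\e>0$. On a log resolution of $\D$, $G$ and $\dv z$ containing $E$ write
$$K_Y+E+F=\pi^*(K_X+\D_\e),\qquad \Phi=F|_E .$$
Let $f:E\to\tC$ be the induced map. The horizontal coefficients of $\Phi$ are less than one, so $\cM=f_*\cO_E(-\fl\Phi)$ contains $f_*\cO_E$ at the generic point.

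As in (\ref{onto}), $\nu_*\cM$ is the restriction of an ideal of $\cO_X$. It is therefore an ideal of $\cO_C$. It follows that $\cM$ has rank one, that $f$ has connected fibers, and that $\cM\subset\cO_{\tC}(-\fc)$. A function of order $i$ at $y$ belongs to $\cM_y$ if and only if $(E,\Phi-if^*y)$ is sub klt over $y$, that is, if and only if $i\geq\fl{b_y}$. Hence $\sum b_y\,y\geq\fc$. Since $x$ is not in the support of $\fc$, Theorem \ref{cbf} gives
$$(K_X+\D_\e)\cdot C\geq\sigma(C)+b_x .$$

Now repeat the argument near $x$ with $\D_\e+c\dv z$. This replaces $b_x$ by $b_x+c$. The surjection (\ref{onto}) yields a germ
$$h\in\cJ\big((1-\e)(\D+c\dv z)\big)_x\quad\text{with}\quad\ord_x(h|_C)=\fl{b_x+c}.$$
For small $\e$ the hypothesis applies to $h$, so $\fl{b_x+c}>j-1$. Thus $b_x\geq j-c>\gamma-\delta$. Let $\e$, and then $\delta$, tend to zero.
\end{proof}

\section{Bases and flags}\label{flags}

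Let $V\subset H^0(X,mL)$ be a subspace of dimension $N>0$. A {\em basis divisor} of $V$ is a $\Q$-divisor
$$D=\frac1{mN}\sum_{i=1}^N\dv s_i\sim_\Q L,$$
where $s_1,\dots,s_N$ is a basis of $V$. A basis is {\em compatible} with a filtration if every subspace of the filtration is spanned by a part of the basis. We use two facts from linear algebra:
\begin{itemize}
\item any two filtrations of $V$ have a common compatible basis;
\item the maximum of $\ord_ED$ over all basis divisors is attained by every basis compatible with the filtration defined by $\ord_E$.
\end{itemize}
To a complete flag $\cF=(\cF_1\subset\cdots\subset\cF_N=V)$ we attach the $\Q$-ideal
$$\fa(\cF)=\prod_{i=1}^N\fb(\cF_i)^{1/mN},$$
where $\fb(\cF_i)$ is the base ideal of $\cF_i$. If $D$ comes from a basis compatible with $\cF$, then $\ord_ED\geq\ord_E\fa(\cF)$ for every $E$.

Until the end of section \ref{chains} we fix positive rational numbers $u_1,\dots,u_{n-1}$ such that
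\begin{equation}\label{strict}
d^r<u_1\cdots u_{r-1}\,(L^r\cdot Z)\quad\text{whenever $Z\supset C$ and $\dim Z=r\geq2$,}
\end{equation}
and we put $u_0=1$. We also fix $a>0$ and a section $\rho\in H^0(X,aL)$ which does not vanish identically on $C$. Let $H=\frac1a\dv\rho$.

\begin{definition}
Let $p$ be a smooth point of an $r$-dimensional variety $Z$. A {\em weighted order} on $Z$ at $p$ is the monomial valuation $w$ with $w(\xi_i)=u_i$, for some analytic coordinates $\xi_0,\dots,\xi_{r-1}$ centered at $p$.
\end{definition}

Changing the $\xi_i$ by terms of high order does not change $w$. So they can be chosen to be regular functions when convenient. For $Z=X$ the valuation $w$ is a multiple of a divisorial one, and its log discrepancy is $u_0+\cdots+u_{n-1}$.

\begin{lemma}\label{space}
Let $Z\supset C$ be a subvariety of dimension $r\geq2$. There are a subspace $V\subset H^0(X,mL)$, a filtration $V^\bullet$ of $V$ and rational numbers $\alpha,\beta\geq 0$ with $\alpha\geq d(1-\beta)$, such that:
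\begin{enumerate}
\item no nonzero element of $V$ vanishes on $Z$, and some nonzero element vanishes on $C$;
\item $D\geq\beta H$ for every basis divisor $D$ compatible with $V^\bullet$;
\item for every weighted order $w$ at a smooth point of $Z$ there is a complete flag $\cF$ of $V$ with $w(\fa(\cF)|_Z)\geq\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $R_m$ be the image of $H^0(X,mL)$ in $H^0(Z,mL)$. Its dimension is $N=(L^r\cdot Z)m^r/r!+O(m^{r-1})$. Choose a basis of $R_m$ compatible with the subspaces $\rho^iR_{m-ai}$. Lift each basis element to $\rho^iH^0(X,(m-ai)L)$, with $i$ as large as possible. Let $V\cong R_m$ be the span of the lifts, and let $V^i$ correspond to $\rho^iR_{m-ai}$. For large $m$ we have $N>h^0(C,mL)$, so (1) holds. Multiplication by $\rho$ is injective on $Z$, so (2) holds with
$$\beta=\frac a{mN}\sum_{i\geq1}\dim R_{m-ai}.$$
This number tends to $1/(r+1)$ as $m\to\infty$.

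Given $w$, choose a basis of $V$ compatible with the filtration by $w(s|_Z)$. Order it by decreasing value, and let $\cF$ be its flag. The number of basis elements of value less than $\lambda$ is at most the number of monomials of weight less than $\lambda$. So (3) holds if $mN\alpha$ is the sum of the weights of the $N$ lightest monomials in $\xi_0,\dots,\xi_{r-1}$. There are asymptotically $\lambda^r/(r!\,u_1\cdots u_{r-1})$ monomials of weight at most $\lambda$. Hence $\alpha$ tends to
$$\frac r{r+1}\big(u_1\cdots u_{r-1}\,(L^r\cdot Z)\big)^{1/r}.$$
By (\ref{strict}) this exceeds $dr/(r+1)$, which is the limit of $d(1-\beta)$. Any large $m$ will do.
\end{proof}

Given spaces $V_0,\dots,V_k$, rational numbers $t_j\geq0$ and a tuple of complete flags $\cF=(\cF^0,\dots,\cF^k)$, we write $\fa(\cF)=\prod\fa(\cF^j)^{t_j}$.

\begin{lemma}\label{limit}
Every sequence of tuples of flags has a subsequence $\cF(i)$, with a limit $\cF$, for which the following holds. Let $\fq$ be a $\Q$-ideal defined near a point $p$, and let $h\in\cJ_-(\fa(\cF)\fq)_p$. Then on some Euclidean neighbourhood $\Omega$ of $p$ the function $h$ is the uniform limit of functions $h_i$, defined for large $i$, with $h_i\in\cJ_-(\fa(\cF(i))\fq)_{p'}$ for all $p'\in\Omega$.
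\end{lemma}
\begin{proof}
By noetherian induction we may assume that the sequence lies in a subvariety $S$ of the product of the flag varieties, and that each proper closed subset of $S$ contains only finitely many terms. Replace $S$ by a projective resolution and lift the sequence. Then pass to a subsequence $s_i$ converging to a point $s$.

Let $\fq$ be defined on the open set $U$. The universal flags and $\fq$ give a $\Q$-ideal $\mathfrak A$ on $U\times S$. For every exponent $\theta$ the restriction theorem gives
$$\cJ(\mathfrak A_s^\theta)\subset\cJ(\mathfrak A^\theta)\cdot\cO_{U\times\{s\}}.$$
The same holds with equality at all points of a dense open subset of $S$ which is independent of $\theta$, see \cite[9.5]{La}. Taking $\theta$ close to one, both statements hold for $\cJ_-$. So $h$ is the restriction of a germ $\tilde h\in\cJ_-(\mathfrak A)_{(p,s)}$, and we take $h_i=\tilde h(\cdot,s_i)$.
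\end{proof}

\section{Chains of centers}\label{chains}

We first cut down to $C$, keeping all choices of bases available.

\begin{proposition}\label{chain}
There are subvarieties
$$X=Z_0\supsetneq Z_1\supsetneq\cdots\supsetneq Z_l=C,$$
data $(V_j,V_j^\bullet,\alpha_j,\beta_j)$ attached to $Z_j$ by Lemma \ref{space} and rational numbers $t_j\geq0$ for $j<l$, and prime divisors $E_1,\dots,E_l$ over $X$, such that for $1\leq k\leq l$:
\begin{enumerate}
\item $\sum_{j<k}t_jD_j$ is log canonical at $C$ for all basis divisors $D_j$ of $V_j$;
\item $E_k$ is a place of this divisor whenever the bases are compatible with $\ord_{E_k}$;
\item $E_k$ has center $Z_k$ and is isolated on an open set meeting $C$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose we have reached $Z_k\neq C$, and take $V_k$ from Lemma \ref{space}. For $\D=\sum_{j<k}t_jD_j$ and a basis divisor $D_k$ of $V_k$ consider
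$$\sup\{t\geq0:\D+tD_k\text{ is log canonical at }C\}.$$
This is rational or infinite, and by Lemma \ref{space}(1) it is finite for some $D_k$. The tuples of bases form a variety. It has a finite stratification over whose strata the divisors admit simultaneous log resolutions. So the supremum takes only finitely many values. Let $t_k$ be the smallest. Then (1) holds for $k+1$.

For a suitable choice of bases, $\D+t_kD_k$ has a place $E$ with $\ord_ED_k>0$. If $k\geq1$, replace the bases of $V_0,\dots,V_{k-1}$ by bases compatible with both $\ord_E$ and $\ord_{E_k}$. This does not decrease $\ord_E\D$, and $\D+t_kD_k$ stays log canonical at $C$. Now both $E$ and $E_k$ are places.

The center of $E$ lies in the support of $D_k$, which does not contain $Z_k$. Hence the smallest center $Z_{k+1}$ of $\D+t_kD_k$ is strictly contained in $Z_k$. Lemma \ref{tie} gives a place $E_{k+1}$ satisfying (3). Compatible bases maximize the order along $E_{k+1}$, so (2) follows from (1).
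\end{proof}

We have no useful upper bound for the $t_j$. The next proposition shows that a large $t_j$ produces a correspondingly large singularity at a general point of each later center. Set
$$\gamma_k=\sum_{j<k}t_j\alpha_j-(u_1+\cdots+u_{n-1}).$$

\begin{proposition}\label{move}
For $0\leq k\leq l$ there is a dense open set $U_k$ of smooth points of $Z_k$ with the following property. Let $w$ be a weighted order on $Z_k$ at a point $p\in U_k$. Then there are complete flags $\cF=(\cF^0,\dots,\cF^{k-1})$ of $V_0,\dots,V_{k-1}$, refining the filtrations by $\ord_{E_k}$, such that
\begin{equation}\label{order}
w(h|_{Z_k})\geq w(\fg|_{Z_k})+\gamma_k-1
\end{equation}
for every $\Q$-ideal $\fg$ near $p$ none of whose factors vanishes on $Z_k$, and every $h\in\cJ_-(\fa(\cF)\fg)_p$.
\end{proposition}
\begin{proof}
For $k=0$ there are no flags, and (\ref{order}) follows from (\ref{jminus}). Assume the statement for some $k<l$. Write $Z=Z_k$, $Z'=Z_{k+1}$, $E=E_{k+1}$, and let $r>r'$ be the dimensions of $Z$ and $Z'$.

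{\sc Step 1. Moving $Z'$ inside $Z$.} Choose a subvariety $W$ of dimension $r'+1$, with $Z'\subset W\subset Z$, which meets $U_k$. On the normalization $\widetilde W$ choose a prime divisor $T$ mapping onto $Z'$. At a general point $q\in T$ the varieties $\widetilde W$ and $T$ are smooth, the map $T\to Z'$ is \'etale, and the points near $q$ which are not on $T$ map into $U_k$. Let $U_{k+1}$ be a dense open set of smooth points of $Z'$ which are images of such points $q$. We take it inside an open set on which $E$ is isolated.

Let $w$ be a weighted order on $Z'$ at $p\in U_{k+1}$, and let $q$ lie over $p$. Choose regular functions $\xi=(\xi_0,\dots,\xi_{r'-1})$ on $X$ near $p$ whose restrictions to $Z'$ are coordinates defining $w$. If $\tau$ is a local equation of $T$, then $(\xi,\tau)$ are analytic coordinates on $\widetilde W$ at $q$. This gives a holomorphic family of maps $\phi_\tau$ from a polydisc in $\mathbb C^{r'}$ to $Z$, with $\xi\circ\phi_\tau=\mathrm{id}$. The map $\phi_0$ parametrizes $Z'$ near $p$, and $p_\tau=\phi_\tau(0)$ lies in $U_k$ for small $\tau\neq0$. We also regard $w$ as a valuation on the polydisc.

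For $\tau\neq0$ complete $\xi|_Z$ to coordinates on $Z$ at $p_\tau$, by adding equations $\xi_{r'},\dots,\xi_{r-1}$ of the image of $\phi_\tau$. Let $w_\tau$ be the resulting weighted order. For every germ $h$ on $Z$ at $p_\tau$ we have
$$w(h\circ\phi_\tau)\geq w_\tau(h).$$

{\sc Step 2. Monomial ideals.} Choose nonzero $\tau_i\to0$. The induction hypothesis for $w_{\tau_i}$ gives flags of $V_0,\dots,V_{k-1}$. Lemma \ref{space}(3) gives a flag $\cF^k(i)$ of $V_k$. Let $\cF(i)$ be the tuple of these $k+1$ flags, and let $\cF$ be a limit as in Lemma \ref{limit}.

Let $\fq$ be a $\Q$-ideal whose factors are generated by monomials in $\xi_0,\dots,\xi_{r'-1}$. Then $w_{\tau_i}(\fq|_Z)=w(\fq|_{Z'})$. Apply (\ref{order}) at $p_{\tau_i}$ with $\fg=\fa(\cF^k(i))^{t_k}\fq$. It shows that every germ $h_i\in\cJ_-(\fa(\cF(i))\fq)$ at $p_{\tau_i}$ satisfies
$$w(h_i\circ\phi_{\tau_i})\geq w(\fq|_{Z'})+\gamma_{k+1}-1 .$$
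This means that a fixed set of Taylor coefficients of $h_i\circ\phi_{\tau_i}$ vanishes, a condition preserved under uniform limits. By Lemma \ref{limit},
\begin{equation}\label{mono}
w(h|_{Z'})\geq w(\fq|_{Z'})+\gamma_{k+1}-1\quad\text{for all }h\in\cJ_-(\fa(\cF)\fq)_p .
\end{equation}

{\sc Step 3. Arbitrary ideals.} For each $j\leq k$ choose a basis $s_1,\dots,s_N$ of $V_j$ which is compatible with $\ord_E$ and such that $s_1,\dots,s_i$ span $\cF^j_i$. Consider the subspaces
\begin{align*}
P_i&=\langle s_\mu:\ \mu\leq i,\ \ord_Es_\mu=\ord_Es_i\rangle,\\
P'_i&=P_i+\langle s_\mu:\ \ord_Es_\mu>\ord_Es_i\rangle .
\end{align*}
After reordering, the $P'_i$ form a complete flag of $V_j$ which refines the filtration by $\ord_E$. Let $\cF'$ be the tuple of these flags. We show that it has the required property.

Let $\fa$ be obtained from $\fa(\cF)$ by replacing each $\fb(\cF^j_i)$ with the smaller ideal $\fb(P_i)$. By Proposition \ref{chain}(2) we have $\ord_E\fa=A(E)$. Given $\fg=\prod\fg_\lambda^{c_\lambda}$, let $\fq_\lambda$ be generated by the monomials in $\xi_0,\dots,\xi_{r'-1}$ of weight at least $w(\fg_\lambda|_{Z'})$, and put $\fq=\prod\fq_\lambda^{c_\lambda}$. Both $\fg_\lambda$ and $\fq_\lambda$ have order zero along $E$, and near $p$
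$$\fg_\lambda\subset\fq_\lambda+\cI_{Z'}=\fq_\lambda+\{h:\ord_Eh>0\}.$$
So Lemma \ref{swap} applies to $\fa\fq$ and $\fa(\cF')\fg$. Every element of $\cJ_-(\fa(\cF')\fg)_p$ thus agrees on $Z'$ with an element of $\cJ_-(\fa\fq)_p\subset\cJ_-(\fa(\cF)\fq)_p$. Since $w(\fq|_{Z'})=w(\fg|_{Z'})$, we conclude by (\ref{mono}).
\end{proof}

\section{The Main Result}

We first record how $\sigma(C)$ controls speciality.

\begin{lemma}\label{curve}
Let $M$ be a line bundle on $C$, and let $\zeta\subset C$ be a subscheme of length $\ell\geq0$ with $H^1(C,\cI_{\zeta/C}\otimes M)\neq0$. Then $\deg M-\ell\leq 2p_a(C)-2$. If $\zeta$ is reduced or empty, then $\deg M-\ell\leq\sigma(C)$.
\end{lemma}
\begin{proof}
By duality $\cI_{\zeta/C}\otimes M$ injects into $\omega_C$. Comparing Euler characteristics gives the first bound. Let $\zeta$ be reduced, and let $P$ be the sum of its points which are smooth on $C$. Then $\nu_*\cO_{\tC}(-\fc-P)$ has finite colength in $\cI_{\zeta/C}$. Hence $H^1(\tC,\nu^*M(-\fc-P))\neq0$, which gives the second bound.
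\end{proof}

\begin{theorem}\label{main}
Let $u_1,\dots,u_{n-1}$ be positive real numbers such that
$$(L\cdot C)^r\leq u_1\cdots u_{r-1}\,(L^r\cdot Z)$$
for every subvariety $Z\supset C$ of dimension $r$, $2\leq r\leq n$. Then
$$\sigma(C)\leq K_X\cdot C+u_1+\cdots+u_{n-1}.$$
In particular the right hand side bounds $2g-2$, it bounds $2p_a(C)-2$ if $C$ is Gorenstein, and it bounds the degree of every line bundle $M$ with $H^1(C,M)\neq0$.
\end{theorem}
\begin{proof}
It is enough to prove the inequality after an arbitrarily small increase of the $u_i$. We may therefore assume that they are rational and satisfy (\ref{strict}). Take the data of Proposition \ref{chain}. Choose a point $x\in U_l\subset C$ outside the support of $H$. Let $\cF$ be the flags given by Proposition \ref{move} for $w=\ord_x$.

For each $j<l$ choose a basis of $V_j$ compatible with both $\cF^j$ and $V_j^\bullet$, and let $D_j$ be its basis divisor. By Lemma \ref{space}(2) the divisor
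$$\D=\sum_{j<l}t_j(D_j-\beta_jH)$$
is effective. It agrees with $\sum t_jD_j$ on a Zariski neighbourhood of $x$. The flags refine the filtrations by $\ord_{E_l}$. So by Proposition \ref{chain} the divisor $\D$ is log canonical at $C$ and has $E_l$ as a place.

Let $z\in\cO_{X,x}$ restrict to a local parameter on $C$. For every rational $c\geq0$ we have
$$\cJ_-(\D+c\dv z)_x\subset\cJ_-(\fa(\cF)\cdot(z)^c)_x .$$
By (\ref{order}) the hypothesis of Lemma \ref{adj} holds with $\gamma=\gamma_l$. Therefore
\begin{align*}
\sigma(C)&\leq K_X\cdot C+\D\cdot C-\gamma_l\\
&=K_X\cdot C+\sum_{j<l}t_j\big(d(1-\beta_j)-\alpha_j\big)+u_1+\cdots+u_{n-1}.
\end{align*}
Since $\alpha_j\geq d(1-\beta_j)$, the middle sum is not positive. The assertion on special line bundles follows from Lemma \ref{curve}.
\end{proof}

\begin{corollary}\label{proj}
Let $C\subset\pn{n}$ be an integral curve of degree $d$. Let $s_1=d,s_2,\dots,s_{n-1},s_n=1$ be positive numbers such that $C$ lies on no $r$-dimensional variety of degree less than $s_r$. Then
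$$e(C)\leq\frac{\sigma(C)}d\leq\sum_{i=1}^{n-1}\frac{s_i}{s_{i+1}}-(n+1).$$
\end{corollary}
\begin{proof}
The first inequality is Lemma \ref{curve}. For the second take $u_i=d\,s_i/s_{i+1}$, so that $u_1\cdots u_{r-1}=d^r/s_r$.
\end{proof}

\section{Examples}
The following examples show that Theorem \ref{main} is sharp in every dimension.

\begin{ex}{\sc Surfaces.}
For $n=2$ the curve is Gorenstein and $\sigma(C)=K_X\cdot C+C^2$. Taking $u_1=d^2/L^2$, the theorem reads $(C^2)(L^2)\leq(L\cdot C)^2$. This is the Hodge index inequality.
\end{ex}

\begin{ex}{\sc Complete intersections.}
Let $C\subset\pn{n}$ be an integral complete intersection of degrees $a_1\leq\cdots\leq a_{n-1}$, and let $Z\supset C$ have dimension $r$. The forms of degree $a_j$ vanishing on $C$ have a base locus of dimension at most $n-j$. So general such forms of degrees $a_{n-r+1},\dots,a_{n-1}$ cut $Z$ in a curve containing $C$. By B\'ezout's theorem $\deg Z\geq s_r:=a_1\cdots a_{n-r}$. Corollary \ref{proj} gives $e(C)\leq\sum a_i-n-1$, and here equality holds.
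\end{ex}

\begin{ex}\label{universal}{\sc A universal bound.}
Since $L^r\cdot Z\geq1$ we can always take $u_1=d^2$ and $u_2=\cdots=u_{n-1}=d$. Thus on every polarized manifold
$$\sigma(C)\leq K_X\cdot C+d(d+n-2).$$
Plane curves in $\pn{n}$ attain this bound.

For $d=1$ it is attained in every genus. Let $X$ be the $n$-th symmetric product of a smooth curve $B$. Let $L$ be the ample class of the divisors $X_b=\{D:D\geq b\}$, so that $L^n=1$. For distinct points $b_1,\dots,b_{n-1}$ the $X_{b_i}$ meet transversally along a copy $C$ of $B$. Then $d=1$ and $2g-2=K_X\cdot C+n-1$.
\end{ex}

\section{Applications}

\noindent{\sc Threefolds of Picard number one.} Halphen's bound holds on every such threefold. No hypothesis on the canonical class or on the sections of $L$ is needed.

\begin{corollary}\label{cy}
Let $X$ be a smooth projective threefold on which every divisor is numerically equivalent to an integer multiple of $L$. Let $s\geq1$, and assume that $C$ lies on no surface of class $jL$ with $j<s$. Then
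$$\sigma(C)\leq K_X\cdot C+\frac{d^2}{sL^3}+sd .$$
In particular, if $K_X$ is numerically trivial, every integral Gorenstein curve satisfies
$$p_a(C)\leq\frac{d^2}{2L^3}+\frac d2+1,$$
and the same bound holds for the geometric genus of every integral curve.
\end{corollary}
\begin{proof}
Every surface $Z\supset C$ has $L^2\cdot Z\geq sL^3$. Apply Theorem \ref{main} with $u_1=d^2/(sL^3)$ and $u_2=sd$. The case $s=1$ gives the last statement.
\end{proof}

The vanishing of Gopakumar--Vafa invariants in \cite{LR, Li} is deduced from a bound for all one dimensional subschemes. We do not obtain a bound in that generality.

\vskip10pt
\noindent{\sc Higher order embeddings.} A line bundle is $k$-very ample if every subscheme of length at most $k+1$ imposes independent conditions on its sections. The natural extension of Fujita's conjecture is that $K_X+(n+1+k)L$ is $k$-very ample. The example of $\pn{n}$ shows that the coefficient cannot be lowered. For surfaces see \cite{BS}. In any dimension, Angehrn and Siu \cite{AS} separate $k+1$ distinct points with a coefficient which grows like $nk$. For large $k$ we reach the optimal coefficient.

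\begin{theorem}\label{points}
There is $k_0=k_0(X,L)$ such that for $k\geq k_0$ the series $|K_X+(n+1+k)L|$ separates any $k+1$ distinct points of $X$. If every integral curve of $L$-degree one is Gorenstein, then it is $k$-very ample.
\end{theorem}

The reduction to curves is of Cayley--Bacharach type, compare \cite{BGM}.

\begin{lemma}\label{cb}
Let $M=K_X+mL$ with $m$ large. Let $\zeta\subset X$ be a subscheme of length at most $m$ which imposes dependent conditions on $H^0(X,M)$. Then there is an integral curve $C$ with $L\cdot C=1$ and $H^1(C,\cI_{\zeta\cap C/C}\otimes M)\neq0$.
\end{lemma}
\begin{proof}
Embed $X$ in projective space by $\cO_X(1)=aL$. The constants implied by $O(1)$ depend only on $X$, $L$ and $a$. Put $t=\fl{m/(a(n+1))}$, and let $B\subset X$ be the scheme cut out by the forms of degree $t$ which vanish on $\zeta$. Its Hilbert function satisfies $h_B(t)=h_\zeta(t)\leq m$. A variety of dimension at least two has Hilbert function at least $\binom{t+2}2$, so $\dim B\leq1$. If $b$ is the degree of the one-cycle of $B$, a general hyperplane section gives
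$$m\geq h_B(t)\geq\sum_{i=0}^t\min(i+1,b).$$
Hence $b=O(1)$. The integral curves $C_j\subset B$ thus belong to a bounded family. Their arithmetic genera and canonical degrees are $O(1)$, their ideals are generated in degree $O(1)$, and $H^1(\cI_{C_j}\otimes M)=0$ for large $m$.

The Koszul complex of the forms defining $B$ is exact off $B$. By Kodaira vanishing $H^i(M(-it))=0$ for $i\geq1$. Since $\dim B\leq1$, it follows that $H^1(\cI_B\otimes M)=0$, see \cite[App. B]{La}. The hypothesis on $\zeta$ then gives $H^1(\cI_{\zeta/B}\otimes M)\neq0$.

The image of $\prod_j\cI_{C_j}^b$ in $\cO_B$ has finite support. Pass from $\cO_X$ to this ideal by multiplying by one factor at a time, and refine each step by removing one generator at a time. This gives a filtration of $\cO_B$ by ideals. Each quotient has finite support or is isomorphic to some $\cO_{C_j}(-c)$ with $c=O(1)$.

Intersect this filtration with $\cI_{\zeta/B}$. After twisting by $M$, one of the resulting quotients has nonzero $H^1$. That quotient has the form $\cI_{\zeta'/C}(-c)$, where $C=C_j$ and $\cO_{\zeta'}$ is a subquotient of $\cO_\zeta$. In particular $\zeta'\subset\zeta\cap C$. By Lemma \ref{curve},
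$$m\geq\operatorname{length}(\zeta\cap C)\geq m(L\cdot C)-O(1).$$
So $L\cdot C=1$, and $\cI_C\cO_\zeta$ has length $O(1)$.

Let $\lambda$ be a nonzero functional on $H^0(M|_\zeta)$ which kills the global sections. Let $f$ be a generator of $\cI_C$, of degree $c'=O(1)$. The functional $h\mapsto\lambda(fh)$ kills $H^0(X,M(-c'))$ and factors through a subscheme of length $O(1)$. For large $m$ it is therefore zero. Thus $\lambda$ factors through $\zeta\cap C$, so this scheme imposes dependent conditions. As $H^1(\cI_C\otimes M)=0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{points}]
Let $m=n+1+k$, and suppose that a subscheme $\zeta$ of length at most $k+1$ imposes dependent conditions. Let $C$ be the curve of Lemma \ref{cb}. If $\zeta$ is reduced or $C$ is Gorenstein, Lemma \ref{curve} gives
$$K_X\cdot C+n=M\cdot C-(k+1)\leq\sigma(C).$$
But $\sigma(C)\leq K_X\cdot C+n-1$ by Example \ref{universal}, a contradiction.
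\end{proof}

\begin{thebibliography}{DRS2}

\bibitem[AZ]{AZ} H. Abban, Z. Zhuang, {\em K-stability of Fano varieties via admissible flags}, Forum Math. Pi 10 (2022).

\bibitem[Am]{Am} F. Ambro, {\em Shokurov's boundary property}, J. Differential Geom. 67 (2004).

\bibitem[AS]{AS} U. Angehrn, Y.-T. Siu, {\em Effective freeness and point separation for adjoint bundles}, Invent. Math. 122 (1995).

\bibitem[BMT]{BMT} A. Bayer, E. Macr\`\i, Y. Toda, {\em Bridgeland stability conditions on threefolds I: Bogomolov--Gieseker type inequalities}, J. Algebraic Geom. 23 (2014).

\bibitem[BS]{BS} M. Beltrametti, A. J. Sommese, {\em Zero cycles and $k$-th order embeddings of smooth projective surfaces}, Sympos. Math. 32 (1991).

\bibitem[BGM]{BGM} A. Bigatti, A. V. Geramita, J. Migliore, {\em Geometric consequences of extremal behavior in a theorem of Macaulay}, Trans. Amer. Math. Soc. 346 (1994).

\bibitem[BJ]{BJ} H. Blum, M. Jonsson, {\em Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020).

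\bibitem[CCD]{CCD} L. Chiantini, C. Ciliberto, V. Di Gennaro, {\em On the genus of projective curves verifying certain flag conditions}, Boll. Un. Mat. Ital. B (7) 10 (1996).

\bibitem[DF]{DF} V. Di Gennaro, D. Franco, {\em A speciality theorem for curves in $\pn{5}$}, Geom. Dedicata 129 (2007).

\bibitem[DRS1]{DRS1} V. Di Gennaro, A. Rapagnetta, P. Sabatino, {\em On the genus of a curve in a projective $3$-fold}, arXiv:2601.17852.

\bibitem[DRS2]{DRS2} V. Di Gennaro, A. Rapagnetta, P. Sabatino, {\em The genus of a curve on Calabi--Yau threefolds}, arXiv:2610.25065.

\bibitem[FO]{FO} K. Fujita, Y. Odaka, {\em On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. 70 (2018).

\bibitem[GP]{GP} L. Gruson, C. Peskine, {\em Genre des courbes de l'espace projectif}, Lecture Notes in Math. 687, Springer, 1978.

\bibitem[Ka1]{Ka1} Y. Kawamata, {\em On Fujita's freeness conjecture for $3$-folds and $4$-folds}, Math. Ann. 308 (1997).

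\bibitem[Ka2]{Ka2} Y. Kawamata, {\em Subadjunction of log canonical divisors II}, Amer. J. Math. 120 (1998).

\bibitem[La]{La} R. Lazarsfeld, {\em Positivity in Algebraic Geometry I, II}, Springer, 2004.

\bibitem[Li]{Li} Z. Liu, {\em Castelnuovo bound for curves in projective $3$-folds}, preprint, 2024.

\bibitem[LR]{LR} Z. Liu, Y. Ruan, {\em Castelnuovo bound and higher genus Gromov--Witten invariants of quintic $3$-folds}, preprint, 2022.

\bibitem[MS]{MS} E. Macr\`\i, B. Schmidt, {\em Derived categories and the genus of space curves}, Algebr. Geom. 7 (2020).

\bibitem[OA]{OA} OpenAI, {\em Fujita's freeness conjecture}, preprint, 2026, github.com/openai/math.

\end{thebibliography}

\end{document}
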